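\documentclass[journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}

\title{Interior Point Methods are Nearly Round Optimal for Decentralized Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies how many communication rounds a network needs to minimize a sum of convex functions of $p$ variables when local computation is free and messages are long enough to carry Hessians or any other polynomial amount of data. Between two nodes, accelerated gradient descent takes about $\sqrt{\kappa}\log(1/\eps)$ rounds for condition number $\kappa$, and an interior point method takes about $\sqrt{p}\log(1/\eps)$. The better of the two is shown to be optimal up to a subpolynomial factor: every randomized algorithm needs $\min\{\kappa,p\}^{1/2-o(1)}\log(1/\eps)$ rounds. No span or oracle restriction is imposed, and on a network the bound is multiplied by the distance between the data. Linear programs with small integer coefficients likewise require $p^{1/2-o(1)}$ rounds at inverse polynomial accuracy, and as many passes in the streaming model with polynomial memory. The proofs rest on an explicit encoding of $T$ steps of pointer chasing by linear inequalities in only $T^{2+o(1)}$ variables.
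\end{abstract}

\begin{IEEEkeywords}
Multi-agent network, decentralized optimization, second order methods, interior point methods, communication complexity.
\end{IEEEkeywords}

\section{Introduction}\label{sec_intro}

In decentralized optimization the data that define a problem are spread over a network, and progress toward a solution is paid for in communication. Let $n$ nodes form a connected graph of diameter $D$, and let node $i$ hold a convex function $f_i:\R^p\to\R$. The task is to approximate
\begin{equation}\label{eq_problem}
\x^*=\operatorname*{argmin}_{\x}\ \sum_{i=1}^n f_i(\x).
\end{equation}
Estimation in sensor networks and the training of classifiers on partitioned data are standard instances \cite{Boyd11}.

Methods for \eqref{eq_problem} can be sorted by what they transmit. One group exchanges vectors. It includes gradient methods \cite{Nedic09,Scaman17}, decentralized ADMM \cite{Shi14}, and the DQM method of Mokhtari, Shi, Ling, and Ribeiro \cite{DQM}, which uses local Hessians to approach the rate guaranteed for ADMM. The best guarantee in this group is $O(D\sqrt\kappa\log(1/\eps))$ rounds for condition number $\kappa$ and accuracy $\eps$ \cite{Scaman17}. A second group also exchanges Hessians; see, e.g., \cite{Agafonov26}. Interior point methods \cite{NN94} belong to this group and replace $\sqrt\kappa$ by $\sqrt{np}$. For linear programs, the weighted path of \cite{LS14} brings this factor down to about $\sqrt p$, and it has distributed \cite{Ghadiri24} and streaming \cite{Liu23} implementations.

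Both groups spend local work, and the second also spends bandwidth, in order to save rounds. Existing lower bounds do not say how far this exchange can go. The $\sqrt\kappa$ bounds of \cite{AS15,Scaman17} restrict the form of the iterates, and \cite{AS15} asks for multi-round bounds free of such assumptions. They use quadratic costs, for which one exchange of Hessians and gradients suffices. The bounds of \cite{Woodworth18} limit each node to oracle queries and need a large dimension. Bounds on the total number of bits \cite{TL87,AK21,VWW20,Ghadiri24} are unconditional, but they stop constraining rounds once a Hessian fits in a message. The round lower bound for linear programs in \cite{AKZ19} concerns fixed dimension. Closest in form are the bounds for parallel oracle queries, of order $p^{1/3}$ in \cite{Nem94} and $\sqrt p$ in \cite{Bubeck19} up to logarithms. They depend on directions hidden from the algorithm, and so do not apply to a node that knows its own function.

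If Hessians and local minimization save rounds, one may hope that higher derivatives, samples of the data, or some entirely different message would save many more. We show that they do not in the worst case. The contribution of this paper is to prove, for arbitrary randomized algorithms with messages of polynomial length, that: (i) linear feasibility at inverse polynomial accuracy needs $Dp^{1/2-o(1)}$ rounds; (ii) on networks with $n=p^{o(1)}$ nodes, the round complexity of smooth strongly convex problems is $D\min\{\kappa,p\}^{1/2\pm o(1)}\log(1/\eps)$.

We first fix the model, record the classical upper bounds, and recall the pointer chasing problem of \cite{NW93} (Section \ref{sec_model}). This problem is a standard source of round and pass lower bounds; see, e.g., \cite{GO16}. The direct way to express $T$ of its steps by linear inequalities takes about $T^3$ variables. Our main construction takes $T^{2+o(1)}$ (Section \ref{sec_encoding} and Proposition \ref{prop_encoding}). It yields the bound for linear programs (Theorem \ref{thm_lp} and Corollary \ref{cor_stream}) and, after interpolation, the bound for smooth costs (Theorem \ref{thm_smooth}). We close by matching these bounds with known methods and stating the gaps that remain (Section \ref{sec_comparison}).

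\medskip\noindent{\bf Notation.} Vectors are in boldface and $\|\cdot\|$ is the Euclidean norm. The field with $h$ elements, for $h$ prime, is $\F_h=\{0,\dots,h-1\}$. We write $\log$ for the base two logarithm and $\ln$ for the natural one.

\section{Decentralized Algorithms with Bounded Messages}\label{sec_model}

All $n\geq2$ nodes know the graph and the problem parameters, and they share a random string. In each round every node sends $b$ bits to each neighbor. A message may be any function of the sender's entire input, the random string, and the messages it received in earlier rounds. After $R$ rounds a designated node produces an output, which must be correct with probability at least $2/3$ on every admissible input. We call this a \emph{$b$-bit algorithm}. For problem \eqref{eq_problem}, an output $\hat\x$ is correct if $\|\hat\x-\x^*\|\le\eps$, and the admissible inputs are the following.

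\begin{assumption}\label{as_costs}
Each $f_i$ is twice continuously differentiable, has its minimizer in the unit ball, and satisfies $m\mathbf I\preceq\nabla^2f_i(\x)\preceq M\mathbf I$ for all $\x$, where $m>0$. We write $\kappa:=M/m$.
\end{assumption}

Two classical methods provide the benchmark.

\begin{proposition}\label{prop_upper}
Under Assumption \ref{as_costs} and for $\eps\le1/2$, problem \eqref{eq_problem} is solved by a deterministic $b$-bit algorithm in
\begin{equation}\label{eq_upper}
O\big(D\min\{\sqrt\kappa,\sqrt{np}\}\log(np\kappa/\eps)\big)
\end{equation}
rounds, where $b$ is polynomial in $n$, $p$, and $\log(\kappa/\eps)$.
\end{proposition}
\begin{IEEEproof} See Appendix \ref{app_upper}. \end{IEEEproof}

The lower bounds place data in two parts of the network that are far apart.

\begin{assumption}\label{as_network}
There are sets of nodes $S_A$ and $S_B$, each of size at least $\beta n>0$, at graph distance $\Delta\ge1$ from each other.
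\end{assumption}

Every graph satisfies Assumption \ref{as_network} with $\beta=1/n$ and $\Delta=D$. A path satisfies it with $\beta=1/4$ and $\Delta\ge D/2$.

To define pointer chasing, let $\Sigma=\{0,\dots,\nu-1\}$ with $\nu$ a power of two. Alice holds $\pi_A:\Sigma\to\Sigma$ and Bob holds $\pi_B:\Sigma\to\Sigma$. A sequence $u_0,u_1,\dots$ \emph{follows} $\pi_A$ if $u_{t+1}=\pi_A(u_t)$ at all its even steps $t$. It follows $\pi_B$ if $u_{t+1}=\pi_B(u_t)$ at all its odd steps. The \emph{true path} $u^*$ starts at $u_0^*=0$ and follows both maps. We use the following theorem of Nisan and Wigderson; see \cite{Yeh20} for a sharper form.

\begin{lemma}[\cite{NW93}]\label{lem_nw}
A public coin protocol that uses fewer than $N$ alternating messages and computes the parity of $u_N^*$ with probability at least $2/3$ communicates $\Omega(\nu/N^2)-O(N\log\nu)$ bits.
\end{lemma}

On a network, each alternation costs a trip between $S_A$ and $S_B$.

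\begin{lemma}\label{lem_network}
There is an absolute constant $C_0\ge2$ with the following property. Let Assumption \ref{as_network} hold and let $\nu\ge(nbN)^{C_0}$. Give $\pi_A$ to the nodes of $S_A$, give $\pi_B$ to the nodes of $S_B$, and give no input to the other nodes. Then a $b$-bit algorithm that outputs the parity of $u_N^*$ takes $R\ge\Delta(N-3)/2$ rounds.
\end{lemma}
\begin{IEEEproof} See Appendix \ref{app_network}. \end{IEEEproof}

By Lemma \ref{lem_network}, any polynomial bandwidth is overcome by a polynomially larger alphabet. It remains to fit as many steps as possible into a convex problem with $p$ variables.

\section{Pointer Chasing in Nearly Quadratic Dimension}\label{sec_encoding}

We first describe the idea informally. Attach to each pointer value at time $t$ a linear function of $\x$, which we call its amplitude, and require that the successor have nearly as large an amplitude. Adding these inequalities along the true path forces a positive amplitude at its end. There are many more pointer values than variables, so the true amplitude leaks into the false ones. Every inequality must then have an allowance that covers the leak. Over $T$ steps the allowances add up, which limits the leak to about $1/T$. This costs about $T^2$ variables per step \cite{Alon09}, and $T^3$ in all.

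We instead give each step $T$ addresses. Amplitude leaks only within an address, and the allowance is a variable attached to that address. Each allowance is \emph{prepaid}: an earlier inequality contains the same variable with the opposite sign, so it cancels along every path. An inequality that prepays for a false path meets few true addresses, because addresses are read from a code. It therefore needs only a small allowance of its own, which is prepaid in the same way one level higher.

To make this precise, fix integers $k\ge1$ and $r\ge2$, an odd prime $h$, and a prime $Q$ such that
\begin{equation}\label{eq_parameters}
\nu^k\le 2^r,\qquad hr^{k+1}\le Q\le2hr^{k+1},
\end{equation}
and set $T:=h^k$. Arrange the times $\{0,\dots,T-1\}$ in a complete $h$-ary tree of intervals. The root has level $0$. An interval $I$ of level $j<k$ is divided into $h$ consecutive children $I_0,\dots,I_{h-1}$ of equal length. The leaves are the singletons $\{t\}$ and have level $k$. Write $s(I)$ for the first time in $I$ and $I^+$ for the parent of $I$. For an interval of level $j$ define $\theta_I:=r^{k-j}$.

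A \emph{path} is any sequence $u=(u_0,\dots,u_{T-1})\in\Sigma^T$. Let $t_j$ be the first time of the level $j$ interval containing $t$, so that $t_k=t$. The \emph{record} of $u$ at time $t$ is
\begin{equation}\label{eq_record}
\rho_t(u):=(u_{t_1},\dots,u_{t_k})\in\Sigma^k .
\end{equation}
By \eqref{eq_parameters}, we can assign to the records $\rho\in\Sigma^k$ distinct polynomials $\phi_\rho$ over $\F_h$ and distinct polynomials $\psi_\rho$ over $\F_Q$, all of degree at most $r$. Two polynomials in the same family agree on at most $r$ points, as in the codes of \cite{KS64}. The \emph{address} $\alpha_u(I)\in\F_h^{\,j}$ of a level $j$ interval is the empty string for the root, and is extended to children by
\begin{equation}\label{eq_address}
\alpha_u(I_i):=\big(\alpha_u(I),\ \phi_{\rho_{s(I)}(u)}(i)\big),\qquad i\in\F_h .
\end{equation}

The vector $\x$ has two kinds of coordinates. There is a coordinate $w[I,\alpha]$ for each interval $I$ of level $j\ge1$ and each $\alpha\in\F_h^{\,j}$. There is a coordinate $z[t,\alpha,i,c]$ for each $1\le t\le T-1$, $\alpha\in\F_h^k$, and $i,c\in\F_Q$. The dimension is thus at most
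\begin{equation}\label{eq_dimension}
\sum_{j=1}^kh^{2j}+T^2Q^2\ \le\ 2T^2Q^2 .
\end{equation}
For a path $u$ abbreviate $w_I^u:=w[I,\alpha_u(I)]$. Define its amplitudes by $P_0^u:=1$, $P_T^u:=0$, and
\begin{equation}\label{eq_amplitude}
P_t^u:=\sum_{i\in\F_Q}z\big[t,\alpha_u(\{t\}),i,\psi_{\rho_t(u)}(i)\big],\quad 0<t<T.
\end{equation}
For $0\le t<T$ define the net allowance $c_t^u$ and the affine function $g_t^u$ as
\begin{align}
c_t^u&:=\sum_{I:\,s(I)=t}\theta_Iw_I^u-\sum_{I:\,s(I^+)=t}\theta_Iw_I^u,\label{eq_allowance}\\
g_t^u(\x)&:=1+T\big(P_{t+1}^u-P_t^u+c_t^u\big).\label{eq_link}
\end{align}
Here and below, sums over $I$ exclude the root. Finally, let
\begin{equation}\label{eq_A}
A_t:=1-\frac tT+\sum_{I:\,s(I^+)<t\le s(I)}\theta_I .
\end{equation}
The point $\x^u$ gives the value $1$ to each coordinate $w_I^u$, the value $A_t/Q$ to each of the $Q$ coordinates in \eqref{eq_amplitude} for $0<t<T$, and the value $0$ to all other coordinates.

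\begin{proposition}\label{prop_encoding}
Let $u$ and $v$ be paths with $u_0=v_0$. Then:
\begin{enumerate}[(a)]
\item $\sum_{t=0}^{T-1}g_t^u(\x)=0$ for every $\x$.
\item All entries of $\x^u$ lie in $[0,1]$, and $g_t^u(\x^u)=0$ for all $t$.
\item If $\rho_t(u)=\rho_t(v)$, and either $t=T-1$ or $u_{t+1}=v_{t+1}$, then $g_t^u$ and $g_t^v$ are the same function.
\item If $\rho_t(u)\ne\rho_t(v)$, then $g_t^u(\x^v)\ge1$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof} See Appendix \ref{app_encoding}. \end{IEEEproof}

Part (a) says that nothing is lost along a path. Parts (b)--(d) say that a party may impose $g_t^u\ge0$ at its own steps, for all paths it considers possible, without excluding the point of the true path.

To build smooth costs we also need a gradient for each path. Define
\begin{equation}\label{eq_y}
\y^u:=-\sum_{t\text{ even}}\nabla g_t^u=\sum_{t\text{ odd}}\nabla g_t^u ,
\end{equation}
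where the equality is part (a). Let $d(u,v)$ be the number of times at which the records of $u$ and $v$ differ.

\begin{lemma}\label{lem_geometry}
Let $u\ne v$ be paths with $u_0=v_0$, and set $G:=T^2Q^2$. Then $\|\x^u\|\le G$, $\|\y^u\|\le G$, and
\begin{align}
1/G\le\|\x^u-\x^v\|^2&\le4Q\,d(u,v),\label{eq_dx}\\
\|\y^u-\y^v\|^2&\le4T^2Q^3\,d(u,v).\label{eq_dy}
\end{align}
The inner product $\langle\y^u,\x^u-\x^v\rangle$ is at least $d(u,v)/2$ if both paths follow $\pi_A$, and at most $-d(u,v)/2$ if both follow $\pi_B$.
\end{lemma}
\begin{IEEEproof} See Appendix \ref{app_geometry}. \end{IEEEproof}

Thus $\y^u$ behaves like the gradient of a convex function on Alice's paths, and $-\y^u$ does so on Bob's.

\section{Round Complexity Analysis}\label{sec_analysis}

In this section we turn the encoding into lower bounds. With $C_0$ as in Lemma \ref{lem_network}, all bounds are expressed through
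\begin{equation}\label{eq_tau}
\tau_k(\Lambda,\ell):=\frac{\Lambda^{\frac12-\frac1{k+2}}}{(36\,C_0\,k\,\ell)^{2k}},\qquad k=1,2,\dots
\end{equation}
The argument $\Lambda$ is the available dimension or condition number, and $\ell$ is essentially the logarithm of the message size. If $2\le\log\Lambda\le\ell\le\Lambda$, the choice $k=\lceil\sqrt{\log\Lambda/\log\ell}\,\rceil$ gives
\begin{equation}\label{eq_tau_asymptotic}
\tau_k(\Lambda,\ell)\ \ge\ \sqrt\Lambda\cdot2^{-O(\sqrt{\log\Lambda\,\log\ell})}.
\end{equation}
This is $\Lambda^{1/2-o(1)}$ whenever $\ell=\Lambda^{o(1)}$. The next lemma selects the parameters of the encoding.

\begin{lemma}\label{lem_parameters}
Let $\ell\ge1$, $\tau_k(\Lambda,\ell)\ge1$, and $\nu=2^{\lceil C_0\ell\rceil}$. There are $r$, $h$, and $Q$ as in \eqref{eq_parameters} such that $T=h^k$ satisfies
\begin{equation}\label{eq_choice}
T\ge20\,\tau_k(\Lambda,\ell),\qquad 2^{14}T^2Q^4\le\Lambda .
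\end{equation}
\end{lemma}
\begin{IEEEproof} See Appendix \ref{app_parameters}. \end{IEEEproof}

Our first result concerns the \emph{gap feasibility problem}. Nodes hold linear inequalities in $p$ variables, with integer coefficients and right hand sides of absolute value at most $p$. It is promised that either some point of $[0,1]^p$ satisfies all of them, or every point of $\R^p$ violates one of them by at least $1/p$. The output must say which case holds.

\begin{theorem}\label{thm_lp}
Let $\ell=\log(nbp)$ and let $k$ be such that $\tau_k(p,\ell)\ge1$. On every connected network, a $b$-bit algorithm for the gap feasibility problem takes
\begin{equation}\label{eq_lp_bound}
R\ \ge\ D\,\tau_k(p,\ell)
\end{equation}
rounds. This holds even if there are only $(nbp)^{O(k)}$ inequalities and only two nodes hold any.
\end{theorem}
\begin{IEEEproof} See Appendix \ref{app_lp}. \end{IEEEproof}

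For polynomial $n$ and $b$ and any fixed $\eta>0$, a constant $k$ gives instances of polynomial size that need $Dp^{1/2-\eta}$ rounds when $p$ is large. By \eqref{eq_tau_asymptotic}, the bound is $Dp^{1/2-o(1)}$ even for messages of $2^{p^{o(1)}}$ bits. The same instances apply to algorithms that read the inequalities sequentially.

\begin{corollary}\label{cor_stream}
Let $\ell=\log(2bp)$ and $\tau_k(p,\ell)\ge1$. A randomized streaming algorithm with $b$ bits of memory needs at least $\tau_k(p,\ell)/2$ passes to solve the gap feasibility problem.
\end{corollary}
\begin{IEEEproof}
Two adjacent nodes simulate a pass in two rounds. The first runs the algorithm on its inequalities and sends the memory. The second continues on its own inequalities and sends the memory back. Now apply Theorem \ref{thm_lp} with $n=2$.
\end{IEEEproof}

We turn to smooth costs. To obtain a factor $\log(1/\eps)$ without adding variables, we place a shrunken copy of the construction around each point $\x^u$ and repeat. Nesting of this kind goes back to \cite{NY83}. The resulting data are extended to functions by the interpolation theorem of \cite{THG17}.

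\begin{proposition}\label{prop_smooth}
Let $K\ge1$, $p\ge2T^2Q^2$, and
\begin{equation}\label{eq_constants}
\delta:=\frac1{80G^2},\quad m_0:=\frac1{72Q},\quad M_0:=72T^2Q^3 .
\end{equation}
To each sequence $U\in\Sigma^{K(T-1)+1}$ that starts at $0$ one can assign vectors $\X^U,\Y^U\in\R^p$ of norm at most $2G$ such that:
\begin{enumerate}[(a)]
\item $\|\X^U-\X^V\|\ge\delta^K$ whenever $U\ne V$.
\item For every $\pi_A$ there is an $m_0$-strongly convex function $f_A$ with $M_0$-Lipschitz gradient such that $\nabla f_A(\X^U)=\Y^U$ for all $U$ that follow $\pi_A$.
\item For every $\pi_B$ there is a function $f_B$ of the same kind such that $\nabla f_B(\X^U)=-\Y^U$ for all $U$ that follow $\pi_B$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof} See Appendix \ref{app_smooth}. \end{IEEEproof}

The two gradients cancel at the point of the true path. An accurate minimizer of $f_A+f_B$ therefore reveals $K(T-1)$ pointers, while the dimension and the condition number stay near $T^2$.

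\begin{theorem}\label{thm_smooth}
Let Assumption \ref{as_network} hold. Set $\Lambda:=\min\{p,\beta\kappa\}$, suppose that $\Lambda\ge2$ and $\eps\le\Lambda^{-12}$, and put $\ell:=\log\big(nb\Lambda\log(1/\eps)\big)$. If $\tau_k(\Lambda,\ell)\ge1$, a $b$-bit algorithm that solves \eqref{eq_problem} under Assumption \ref{as_costs} takes
\begin{equation}\label{eq_smooth_bound}
R\ \ge\ \Delta\,\frac{\tau_k(\Lambda,\ell)}{\log\Lambda}\,\log\frac1\eps
\end{equation}
rounds. The hard costs are infinitely differentiable.
\end{theorem}
\begin{IEEEproof} See Appendix \ref{app_main}. \end{IEEEproof}

\subsection{Comparison with achievable rates}\label{sec_comparison}

Together with Proposition \ref{prop_upper}, Theorem \ref{thm_smooth} determines the best linear rate up to a subpolynomial factor.

\begin{corollary}\label{cor_tight}
Let $p\to\infty$ with $n=p^{o(1)}$, $\kappa=p^{\Theta(1)}$, and $2^{-p^{O(1)}}\le\eps\le p^{-12}$. Let $b$ be any sufficiently large polynomial in $p$. On every connected network, the least number of rounds needed to solve \eqref{eq_problem} under Assumption \ref{as_costs} is
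\begin{equation}
D\,\min\{\kappa,p\}^{1/2\pm o(1)}\log(1/\eps).
\end{equation}
\end{corollary}
\begin{IEEEproof}
The upper bound is \eqref{eq_upper}. For the lower bound use Theorem \ref{thm_smooth} with $\beta=1/n$ and $\Delta=D$. Then $\Lambda=\min\{\kappa,p\}^{1-o(1)}$ and $\ell=O(\log p)$, so \eqref{eq_tau_asymptotic} applies.
\end{IEEEproof}

The change of regime occurs at $\kappa\approx p$. Below it, neither local Hessians as in DQM, nor exact local minimization as in ADMM, nor transmitted Hessians improve on accelerated gradient descent by a polynomial factor. Above it, second order information does give a polynomial saving, and path following already obtains essentially all of it.

For linear programs, Corollary \ref{cor_stream} matches in the exponent the algorithm of \cite{Liu23}, which uses $\sqrt p\log(1/\eps)$ passes and $p^2$ space up to logarithmic factors. Theorem \ref{thm_lp} also limits centralized methods. Consider any method that accesses the constraints only through sums or maxima of polynomially many finite precision quantities, each computed from one constraint and from earlier aggregates. Gradients and Hessians of weighted barriers, leverage score updates, and line searches all have this form. Each aggregation is one round between two nodes, so $p^{1/2-o(1)}$ of them are needed.

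Logistic regression, the test problem of \cite{DQM}, is covered as well. Replace each inequality $\langle\mathbf a,\x\rangle+a_0\ge0$ of a gap feasibility instance by the sample $(2p\mathbf a,\,2pa_0+1)$, add the sample $(\mathbf 0,1)$, and label all samples $+1$. A feasible $\x$ gives the classifier $(\x,1)$ with all margins at least $1$, and a multiple of it, logarithmic in the number of samples, has total loss below $0.1$. In the other case every classifier has a nonpositive margin and total loss at least $\ln2$.

Two qualifications are in order. For large $n$, the factor $\sqrt n$ in \eqref{eq_upper} is not matched by Theorem \ref{thm_smooth}. Also, the Lipschitz constant of the Hessians of our costs grows as $\eps$ decreases. This is unavoidable, since for a fixed constant Newton's method eventually converges quadratically.

\section{Conclusions}

Pointer chasing over $T$ steps was encoded by linear inequalities in $T^{2+o(1)}$ variables, using allowances that are prepaid along a tree of time intervals. The encoding shows that the $\sqrt p$ rounds of interior point methods cannot be reduced by a polynomial factor with any local computation and any polynomial message size. The same holds for passes over a streamed linear program. For smooth strongly convex costs on networks of subpolynomial size, it identifies $\min\{\sqrt\kappa,\sqrt p\}$ as the quantity that governs the optimal linear rate. Whether the subpolynomial loss in \eqref{eq_tau_asymptotic} can be made polylogarithmic remains open.

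\appendices

\section{Proof of Proposition \ref{prop_upper}}\label{app_upper}

Both methods are classical, and we only check their communication. Scale the costs so that $m=1$. Then $\|\nabla f_i(\mathbf 0)\|\le\kappa$ and $\|\x^*\|\le\kappa$. In $2D$ rounds the designated node can broadcast a point and collect a reply from every node, using messages as long as $n$ replies.

If $\kappa\le np$, run accelerated gradient descent on the average cost for $S=O(\sqrt\kappa\log(\kappa/\eps))$ steps \cite{Nesterov04}. A step is an $O(1)$-Lipschitz function of the last two iterates, so $O(S+\log p)$ bits per entry suffice.

If $\kappa>np$, define the convex bodies
\[
\mathcal K_i=\{(\x,s_i):\|\x\|\le\kappa,\ f_i(\x)-f_i(\mathbf 0)\le s_i\le4\kappa^3\}.
\]
We have $|f_i(\x)-f_i(\mathbf 0)|\le2\kappa^3$ for $\|\x\|\le\kappa$. Hence $\mathcal K_i$ has diameter $O(\kappa^3)$ and contains the unit ball around $(\mathbf 0,3\kappa^3)$. By strong convexity, it suffices to minimize $\sum_is_i$ over these constraints to accuracy $\eps^2/2$. Node $i$ knows the universal barrier of $\mathcal K_i$, whose parameter is $O(p)$ \cite{NN94}. The sum of these barriers has parameter $\vartheta=O(np)$. Two-phase short step path following from $\x=\mathbf 0$, $s_i=3\kappa^3$ takes $S=O(\sqrt{np}\log(np\kappa/\eps))$ steps \cite{NN94,Nesterov04}. Each step uses one gradient and one Hessian per node.

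The method tolerates rounding. If the Newton decrement is at most $0.1$, multiplying the path parameter by $1\pm1/(20\sqrt\vartheta)$ leaves it below $0.16$. A Newton step brings it below $0.04$, and a further error of local norm $0.01$ keeps it below $0.1$. The Hessian and its inverse are polynomially bounded at the start and change by a constant factor per step. Therefore $O(S)$ bits per entry give the required precision.

\section{Proof of Lemma \ref{lem_network}}\label{app_network}

Alice and Bob simulate the algorithm, using public coins for its random string. Suppose Alice knows all messages sent by $S_B$ in rounds up to $a$. We claim that she can compute the round $t$ messages of any node at distance $e$ from $S_B$ whenever $t\le a+e$. For $e=0$ this is the hypothesis. For $e\ge1$ she knows the input of the node. Its neighbors are at distance at least $e-1$ from $S_B$, so she knows their messages up to round $t-1$ by induction on $t$. This proves the claim.

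In particular, Alice can compute all messages of $S_A$ up to round $a+\Delta$. The symmetric statement holds for Bob. One message from each party thus advances the simulation by $\Delta$ rounds. After $2\lceil R/\Delta\rceil$ messages, both know everything sent by $S_A\cup S_B$. One of them can then compute the output and announce it.

If $R<\Delta(N-3)/2$, this protocol has at most $N-1$ messages and at most $n^2bR+1\le n^3bN$ bits. The hypothesis on $\nu$ gives $N\le\nu^{1/C_0}$, $n^3bN\le\nu^{3/C_0}$, and $\nu\ge2^{C_0}$. For a large enough absolute constant $C_0$ this contradicts Lemma \ref{lem_nw}.

\section{Proof of Proposition \ref{prop_encoding}}\label{app_encoding}

\emph{Part (a).} Each nonroot interval $I$ contributes $\theta_Iw_I^u$ to \eqref{eq_allowance} at time $s(I)$ and $-\theta_Iw_I^u$ at time $s(I^+)$. Hence $\sum_tc_t^u=0$, and summing \eqref{eq_link} gives $T+T(P_T^u-P_0^u)=0$.

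\emph{Part (b).} If $I$ appears in \eqref{eq_A}, then $t\in I^+$. At most $h$ intervals of each level have this property. Since $r\ge2$, for $0\le t<T$ we obtain
\begin{equation}\label{eq_A_bounds}
\frac1T\le A_t\le1+h\sum_{j=1}^kr^{k-j}\le hr^k\le\frac Qr .
\end{equation}
The entries of $\x^u$ therefore lie in $[0,1]$. Since $A_0=1$ and $A_T=0$, we have $P_t^u=A_t$ at $\x^u$ for all $0\le t\le T$. The indicator of $s(I^+)<t\le s(I)$ is the indicator of $s(I^+)<t$ minus that of $s(I)<t$. Consequently,
\[
A_{t+1}-A_t=-\frac1T+\sum_{I:\,s(I^+)=t}\theta_I-\sum_{I:\,s(I)=t}\theta_I .
\]
The right hand side equals $-1/T-c_t^u$ at $\x^u$, so $g_t^u(\x^u)=0$.

\emph{Part (c).} For $j\ge1$ we have
\[
\rho_{t_j}(u)=(u_{t_1},\dots,u_{t_j},u_{t_j},\dots,u_{t_j}),
\]
while $\rho_0(u)=(u_0,\dots,u_0)$. Thus $u_0$ and $\rho_t(u)$ determine the record at the first time of every interval containing $t$. By \eqref{eq_address}, they determine the addresses of all these intervals and of their children. Hence they determine $P_t^u$ and $c_t^u$. If $t<T-1$, each time $(t+1)_j$ equals $t_j$ or $t+1$, so $\rho_t(u)$ and $u_{t+1}$ determine $\rho_{t+1}(u)$. Together with $u_0$, this record determines $P_{t+1}^u$. If $t=T-1$, then $P_{t+1}^u=0$.

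\emph{Part (d).} Since $u_0=v_0$, the hypothesis forces $t\ge1$. Evaluate all functions at $\x^v$. Then $w_I^u$ takes the value
\[
e_I:=\begin{cases}1&\text{if }\alpha_u(I)=\alpha_v(I),\\0&\text{otherwise.}\end{cases}
\]
The $i$th term of \eqref{eq_amplitude} is nonzero only if $e_{\{t\}}=1$ and $\psi_{\rho_t(u)}(i)=\psi_{\rho_t(v)}(i)$. The records differ, so the second condition holds for at most $r$ values of $i$. By \eqref{eq_A_bounds} and $\theta_{\{t\}}=1$,
\begin{equation}\label{eq_leak}
P_t^u\ \le\ \frac{rA_t}{Q}\,e_{\{t\}}\ \le\ \theta_{\{t\}}e_{\{t\}} .
\end{equation}
Now let $J$ be any nonleaf interval with $s(J)=t$. It is not the root, because $t\ge1$. By \eqref{eq_address}, $e_{J_i}=1$ requires both $e_J=1$ and $\phi_{\rho_t(u)}(i)=\phi_{\rho_t(v)}(i)$. The latter again holds for at most $r$ values of $i$. Since $\theta_J=r\theta_{J_i}$,
\begin{equation}\label{eq_prepay}
\sum_{i\in\F_h}\theta_{J_i}e_{J_i}\ \le\ \theta_Je_J .
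\end{equation}
Add \eqref{eq_leak} to the inequalities \eqref{eq_prepay} for all such $J$. The right hand sides add up to the first sum in \eqref{eq_allowance}. The left hand sides add up to $P_t^u$ plus the second sum. Hence $c_t^u\ge P_t^u$. As $P_{t+1}^u\ge0$, we conclude from \eqref{eq_link} that $g_t^u(\x^v)\ge1$.

\section{Proof of Lemma \ref{lem_geometry}}\label{app_geometry}

Attach the coordinates $w[I,\cdot]$ to time $s(I)$ and the coordinates $z[t,\cdot,\cdot,\cdot]$ to time $t$. The support of $\x^u$ has at most $k+Q\le2Q$ coordinates attached to time $t$. By the proof of Proposition \ref{prop_encoding}(c), they are determined by $u_0$ and $\rho_t(u)$. Hence the supports of $\x^u$ and $\x^v$ differ in at most $4Q\,d(u,v)$ coordinates.

On this support, an entry of $\x^u$ is at most $1$ and depends only on $I$ or $t$, not on $u$. The vector $\y^u$ vanishes off the same support. A coordinate of $P_t^u$ occurs in $g_{t-1}^u$ and $g_t^u$, so its entry in $\y^u$ is $\pm T$ according to the parity of $t$. The entry of $w_I^u$ is $0$ or $\pm T\theta_I$ according to the parities of $s(I)$ and $s(I^+)$. These entries also do not depend on $u$, and their magnitude is at most $TQ$. This proves \eqref{eq_dy} and the upper bound in \eqref{eq_dx}. It also bounds $\|\x^u\|^2$ and $\|\y^u\|^2$ by $2T^3Q^3\le G^2$.

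Since $u\ne v$, their records differ at some time $t\ge1$. At most $r<Q$ coordinates of $P_t^u$ lie in the support of $\x^v$. Thus $\|\x^u-\x^v\|\ge A_t/Q\ge1/(TQ)$, which is the lower bound in \eqref{eq_dx}.

Suppose both paths follow $\pi_A$. By \eqref{eq_y} and Proposition \ref{prop_encoding}(b),
\[
\langle\y^u,\x^u-\x^v\rangle=\sum_{t\text{ even}}g_t^u(\x^v).
\]
If the records agree at an even time $t$, then $u_t=v_t$, and so $u_{t+1}=v_{t+1}$ unless $t=T-1$. The corresponding term is zero by parts (b) and (c). Every other term is at least $1$ by part (d). Moreover, agreement of the records at an even time implies agreement at the next time. Every odd time of disagreement is therefore immediately preceded by an even one, and the sum is at least $d(u,v)/2$.

If both paths follow $\pi_B$, the inner product equals $-\sum_{t\text{ odd}}g_t^u(\x^v)$. The records agree at time $0$, so the same argument applies with the parities exchanged.

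\section{Proof of Lemma \ref{lem_parameters}}\label{app_parameters}

Take $r=k\lceil C_0\ell\rceil$, so that $\nu^k=2^r$ and $2\le r\le2C_0k\ell$. Put $H=\Lambda^{1/(2k+4)}/(8r^2)$. Since $(36C_0k\ell)^2\ge320r^2$, definition \eqref{eq_tau} gives
\[
H\ge40\,\tau_k(\Lambda,\ell)^{1/k}\ge40 .
\]
By Bertrand's postulate there is an odd prime $h\in[H/2,H]$ and a prime $Q$ as in \eqref{eq_parameters}. Then $T\ge20^k\tau_k(\Lambda,\ell)$, and
\[
2^{14}T^2Q^4\le2^{18}h^{2k+4}r^{4k+4}\le(8hr^2)^{2k+4}\le\Lambda .
\]

\section{Proof of Theorem \ref{thm_lp}}\label{app_lp}

Apply Lemma \ref{lem_parameters} with $\Lambda=p$. By \eqref{eq_dimension} and \eqref{eq_choice}, the encoding fits in $p$ variables. Let $\chi_t(u)\in\{0,1\}$ be the parity of $u_{T-1}$ if $t=T-1$, and let it be zero otherwise. Choose two nodes at distance $D$. The first holds the inequalities
\begin{equation}\label{eq_lp}
g_t^u(\x)\ge\chi_t(u)
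\end{equation}
for all even $t$ and all paths $u$ that start at $0$ and follow $\pi_A$. The second holds \eqref{eq_lp} for all odd $t$ and all paths that start at $0$ and follow $\pi_B$. By Proposition \ref{prop_encoding}(c), there are at most $T\nu^k=(nbp)^{O(k)}$ distinct inequalities. Their coefficients and right hand sides are integers of magnitude at most $TQ\le p$.

Suppose $u^*_{T-1}$ is even, and evaluate any of these inequalities at $\x^{u^*}\in[0,1]^p$. If $\rho_t(u)\ne\rho_t(u^*)$, it holds by part (d) of Proposition \ref{prop_encoding}. If the records agree, then $\chi_t(u)=0$. Both paths obey the map that governs step $t$, so $g_t^u(\x^{u^*})=0$ by parts (b) and (c). Hence the system is feasible.

Suppose $u^*_{T-1}$ is odd. The $T$ inequalities of the path $u^*$ are all present. Their left hand sides add up to $0$ by part (a), and their right hand sides add up to $1$. Every point therefore violates one of them by at least $1/T\ge1/p$.

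The algorithm thus computes the parity of $u_N^*$ for $N=T-1$. Since $nbN\le2^\ell$, Lemma \ref{lem_network} applies. With \eqref{eq_choice} it gives $R\ge D(T-4)/2\ge D\,\tau_k(p,\ell)$.

\section{Proof of Proposition \ref{prop_smooth}}\label{app_smooth}

Pad all vectors with zeros to dimension $p$. We define triples $(\X^U,\Y^U,F^U)$ by induction on $K$, allowing any starting pointer. For $K=0$ the triple is zero. For $K\ge1$, let $u$ be the path formed by the first $T$ entries of $U$. Let $U'$ be the rest of $U$, beginning with the last entry of $u$. Set
\begin{align}
\X^U&:=\x^u+\delta\X^{U'},\qquad\Y^U:=\y^u+\delta\Y^{U'},\nonumber\\
F^U&:=\delta\langle\y^u,\X^{U'}\rangle+\delta^2F^{U'}.\label{eq_recursion}
\end{align}
Lemma \ref{lem_geometry} and induction give $\|\X^U\|\le2G$, $\|\Y^U\|\le2G$, and $|F^U|\le4\delta G^2$. Because $T-1$ is even, if $U$ follows one of the two maps, then so do $u$ and $U'$.

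For $U\ne V$ with the same starting pointer, define
\[
E(U,V):=F^V-F^U-\langle\Y^U,\X^V-\X^U\rangle .
\]
We prove by induction that $\|\X^U-\X^V\|\ge\delta^K$ and that
\begin{equation}\label{eq_gap}
\pm E(U,V)\ge m_0\|\X^U-\X^V\|^2+\frac{\|\Y^U-\Y^V\|^2}{M_0},
\end{equation}
with the plus sign if both sequences follow $\pi_A$ and the minus sign if both follow $\pi_B$.

Suppose first that the initial paths coincide, $u=v$. Then $U'\ne V'$ have the same starting pointer. By \eqref{eq_recursion}, both vector differences are $\delta$ times those of $U'$ and $V'$. The terms containing $\y^u$ cancel in $E(U,V)$, which leaves $E(U,V)=\delta^2E(U',V')$. Both claims follow from the induction hypothesis.

Suppose next that $u\ne v$, and write $d=d(u,v)\ge1$. By \eqref{eq_dx},
\[
\|\X^U-\X^V\|\ge G^{-1/2}-4\delta G\ge\delta\ge\delta^K .
\]
The difference between $E(U,V)$ and $\langle\y^u,\x^u-\x^v\rangle$ equals
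\[
F^V-F^U-\delta\langle\y^u,\X^{V'}-\X^{U'}\rangle-\delta\langle\Y^{U'},\X^V-\X^U\rangle .
\]
Its magnitude is at most $(8+4+8)\delta G^2=1/4$. Lemma \ref{lem_geometry} then yields $\pm E(U,V)\ge d/4$. On the other hand, \eqref{eq_dx} and \eqref{eq_dy} give
\begin{align*}
\|\X^U-\X^V\|^2&\le8Qd+2(4\delta G)^2\le9Qd,\\
\|\Y^U-\Y^V\|^2&\le8T^2Q^3d+2(4\delta G)^2\le9T^2Q^3d .
\end{align*}
By \eqref{eq_constants}, each term on the right of \eqref{eq_gap} is at most $d/8$. This completes the induction and proves part (a).

We now use \cite[Theorem 4]{THG17}. For $0<m_0<M_0$ and finitely many triples, it states that an $m_0$-strongly convex function with $M_0$-Lipschitz gradient, taking the value $F^U$ and the gradient $\Y^U$ at each $\X^U$, exists if and only if every ordered pair satisfies
\[
E(U,V)\ge\frac{m_0\|\mathbf a\|^2+\|\mathbf c\|^2/M_0-2(m_0/M_0)\langle\mathbf a,\mathbf c\rangle}{2(1-m_0/M_0)},
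\]
where $\mathbf a=\X^U-\X^V$ and $\mathbf c=\Y^U-\Y^V$. For sequences that follow $\pi_A$, inequality \eqref{eq_gap} gives $\langle\mathbf a,\mathbf c\rangle=E(U,V)+E(V,U)\ge0$. Since $m_0\le M_0/2$, it also implies the displayed condition. This proves (b). Part (c) follows in the same way from the triples $(\X^U,-\Y^U,-F^U)$.

\section{Proof of Theorem \ref{thm_smooth}}\label{app_main}

Choose the parameters by Lemma \ref{lem_parameters} and set
\[
K:=\Big\lfloor\frac{\log(1/\eps)}{2\log\Lambda}\Big\rfloor-2\ \ge\ \frac{\log(1/\eps)}{4\log\Lambda},
\]
where the inequality uses $\eps\le\Lambda^{-12}$. By \eqref{eq_choice}, $2T^2Q^2\le p$ and $1/\delta=80T^4Q^4\le\Lambda^2$. Hence $\eps\le\delta^{K+2}$. Let $f_A$ and $f_B$ be the functions of Proposition \ref{prop_smooth}, and let $U$ be the true path with $N=K(T-1)$ steps. The gradients of $f_A$ and $f_B$ cancel at $\X^U$, so this point minimizes $f_A+f_B$.

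Let $n_0$ be the number of nodes outside $S_A\cup S_B$. Give each of them the cost $\frac{m_0}{2n}\|\x\|^2$. Give each node of $S_A$ the cost
\begin{equation}\label{eq_local}
\frac1{|S_A|}\Big(f_A(\x)-\frac{n_0m_0}{4n}\|\x\|^2\Big),
\end{equation}
and treat $S_B$ likewise with $f_B$. These costs add up to $f_A+f_B$. Each is $m_0/(2n)$-strongly convex and has an $M_0/(\beta n)$-Lipschitz gradient. The ratio of these constants is
\[
\frac{2M_0}{\beta m_0}\le\frac{2^{14}T^2Q^4}{\beta}\le\frac\Lambda\beta\le\kappa .
\]
The function in parentheses in \eqref{eq_local} is $m_0/2$-strongly convex, and its gradient at $\X^U$ has norm at most $3G$. Its minimizer thus has norm at most $2G+6G/m_0\le1/(2\delta)$. The same holds on $S_B$.

Replace every cost $f(\x)$ by $f(\x/\delta)$, and multiply all costs by the positive constant that turns their common strong convexity bound into $m$. The local minimizers now lie in the ball of radius $1/2$, and the global minimizer is $\delta\X^U$. Next convolve each cost with a smooth probability density supported in the ball of radius $\eps/\kappa$. This makes the costs infinitely differentiable, keeps the curvature between $m$ and $M$, and changes each gradient by at most $m\eps$. The local and global minimizers move by at most $\eps$, so Assumption \ref{as_costs} holds.

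A correct output lies within $2\eps<\delta^{K+1}/2$ of $\delta\X^U$. The points $\delta\X^V$ do not depend on the inputs, and they are $\delta^{K+1}$-separated by Proposition \ref{prop_smooth}(a). The designated node therefore recovers $U$, and with it the parity of $u_N^*$. The costs on $S_A$ depend only on $\pi_A$, those on $S_B$ only on $\pi_B$, and the others on neither. Since $nbN\le nb\Lambda\log(1/\eps)=2^\ell$, Lemma \ref{lem_network} applies. Using $T\ge20\,\tau_k(\Lambda,\ell)\ge20$, we obtain
\[
R\ge\frac{\Delta(N-3)}2\ge\frac{\Delta KT}4\ge\Delta\,\frac{\tau_k(\Lambda,\ell)}{\log\Lambda}\log\frac1\eps ,
\]
which is \eqref{eq_smooth_bound}.

\begin{thebibliography}{99}
\bibitem{Boyd11} S. Boyd, N. Parikh, E. Chu, B. Peleato, and J. Eckstein, ``Distributed optimization and statistical learning via the alternating direction method of multipliers,'' \emph{Found. Trends Mach. Learn.}, vol. 3, 2011.
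\bibitem{Nedic09} A. Nedi\'c and A. Ozdaglar, ``Distributed subgradient methods for multi-agent optimization,'' \emph{IEEE Trans. Autom. Control}, vol. 54, 2009.
\bibitem{Scaman17} K. Scaman, F. Bach, S. Bubeck, Y. T. Lee, and L. Massouli\'e, ``Optimal algorithms for smooth and strongly convex distributed optimization in networks,'' in \emph{Proc. ICML}, 2017.
\bibitem{Shi14} W. Shi, Q. Ling, K. Yuan, G. Wu, and W. Yin, ``On the linear convergence of the ADMM in decentralized consensus optimization,'' \emph{IEEE Trans. Signal Process.}, vol. 62, 2014.
\bibitem{DQM} A. Mokhtari, W. Shi, Q. Ling, and A. Ribeiro, ``DQM: Decentralized quadratically approximated alternating direction method of multipliers,'' arXiv:1508.02073, 2015.
\bibitem{Agafonov26} A. Agafonov \emph{et al.}, ``Decentralized inexact cubic Newton method with consensus procedure,'' arXiv:2605.21169, 2026.
\bibitem{NN94} Y. Nesterov and A. Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
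\bibitem{LS14} Y. T. Lee and A. Sidford, ``Path finding methods for linear programming,'' in \emph{Proc. FOCS}, 2014.
\bibitem{Ghadiri24} M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. P. Woodruff, and G. Ye, ``Improving the bit complexity of communication for distributed convex optimization,'' in \emph{Proc. STOC}, 2024.
\bibitem{Liu23} S. C. Liu, Z. Song, H. Zhang, L. Zhang, and T. Zhou, ``Space-efficient interior point method, with applications to linear programming and maximum weight bipartite matching,'' in \emph{Proc. ICALP}, 2023.
\bibitem{AS15} Y. Arjevani and O. Shamir, ``Communication complexity of distributed convex learning and optimization,'' in \emph{Proc. NIPS}, 2015.
\bibitem{Woodworth18} B. Woodworth, J. Wang, A. Smith, B. McMahan, and N. Srebro, ``Graph oracle models, lower bounds, and gaps for parallel stochastic optimization,'' in \emph{Proc. NeurIPS}, 2018.
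\bibitem{TL87} J. N. Tsitsiklis and Z.-Q. Luo, ``Communication complexity of convex optimization,'' \emph{J. Complexity}, vol. 3, 1987.
\bibitem{AK21} D. Alistarh and J. H. Korhonen, ``Towards tight communication lower bounds for distributed optimisation,'' in \emph{Proc. NeurIPS}, 2021.
\bibitem{VWW20} S. S. Vempala, R. Wang, and D. P. Woodruff, ``The communication complexity of optimization,'' in \emph{Proc. SODA}, 2020.
\bibitem{AKZ19} S. Assadi, N. Karpov, and Q. Zhang, ``Distributed and streaming linear programming in low dimensions,'' in \emph{Proc. PODS}, 2019.
\bibitem{Nem94} A. Nemirovski, ``On parallel complexity of nonsmooth convex optimization,'' \emph{J. Complexity}, vol. 10, 1994.
\bibitem{Bubeck19} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, and A. Sidford, ``Complexity of highly parallel non-smooth convex optimization,'' in \emph{Proc. NeurIPS}, 2019.
\bibitem{NW93} N. Nisan and A. Wigderson, ``Rounds in communication complexity revisited,'' \emph{SIAM J. Comput.}, vol. 22, 1993.
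\bibitem{GO16} V. Guruswami and K. Onak, ``Superlinear lower bounds for multipass graph processing,'' \emph{Algorithmica}, vol. 76, 2016.
\bibitem{Yeh20} A. Yehudayoff, ``Pointer chasing via triangular discrimination,'' \emph{Combin. Probab. Comput.}, vol. 29, 2020.
\bibitem{Alon09} N. Alon, ``Perturbed identity matrices have high rank: Proof and applications,'' \emph{Combin. Probab. Comput.}, vol. 18, 2009.
\bibitem{KS64} W. Kautz and R. Singleton, ``Nonrandom binary superimposed codes,'' \emph{IEEE Trans. Inf. Theory}, vol. 10, 1964.
\bibitem{NY83} A. Nemirovski and D. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{THG17} A. B. Taylor, J. M. Hendrickx, and F. Glineur, ``Smooth strongly convex interpolation and exact worst-case performance of first-order methods,'' \emph{Math. Program.}, vol. 161, 2017.
\bibitem{Nesterov04} Y. Nesterov, \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
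\end{thebibliography}

\end{document}
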